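\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{defn}{Definition}
\newcommand{\bR}{{\bf R}}
\newcommand{\bC}{{\bf C}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cF}{{\cal F}}
\newcommand{\cE}{{\cal E}}
\newcommand{\EH}{{\rm EH}}
\newcommand{\orb}{{\rm orb}}
\newcommand{\rep}{{\rm rep}}
\renewcommand{\Re}{{\rm Re}\,}
\renewcommand{\Im}{{\rm Im}\,}

\begin{document}

\title{Collapsing $G_2$-manifolds from branched maximal sections}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

In this article we construct compact $G_2$-manifolds from the three-dimensional data which Donaldson \cite{D} proposed as their adiabatic limit. We begin with some background. A positive $3$-form $\phi$ on a $7$-manifold is {\it torsion-free} if $\phi$ and $*_\phi\phi$ are closed, and a $4$-dimensional submanifold is {\it co-associative} if $\phi$ vanishes on it. A {\it Kovalev-Lefschetz (KL) fibration} $\pi:M\to B$ maps a closed $7$-manifold to a closed, connected, oriented $3$-manifold. It is a bundle of K3 surfaces outside a link $L\subset B$, and each fibre over $L$ has one ordinary double point.

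The second cohomology of the fibres forms a flat orbifold bundle $\cH$ with fibre $\Lambda\otimes\bR=\bR^{3,19}$, where $\Lambda$ is the K3 lattice. Its holonomy lies in $O(\Lambda)$, and around each meridian of $L$ it is the reflection in a class $\delta$ with $\delta^2=-2$. A class $\Phi\in H^3(M;\bR)$ determines $\chi\in H^1(B;\cH)$, and so a flat affine bundle $\cH_\chi$. A section $h$ of $\cH_\chi$ is {\it positive} if the image of $dh$ is a positive $3$-plane (in a branched sense along $L$), and {\it maximal} if its mean curvature also vanishes. It {\it avoids excess $-2$ classes} if no such class is orthogonal to this $3$-plane, except $\pm\delta$ at points of $L$.

Conjecture 1 of \cite{D} predicts that a positive section avoiding excess $-2$ classes gives closed positive forms with co-associative fibres in the classes $\Phi+k[B]$, for large $k$, and that these can be made torsion-free if $h$ is maximal. The evidence given there is a formal power series solution over a ball disjoint from $L$. We obtain actual solutions on the compact manifold. The data $(B,L,\cH_\chi)$ below are any with the properties just described, and {\it nondegenerate} means that the leading branched term of $h$ vanishes nowhere on $L$ (Definition 1).

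\begin{thm}
Let $h$ be a nondegenerate maximal positive section of $\cH_\chi$ which avoids excess $-2$ classes. Then there is a KL fibration $\pi:M\to B$ and a class $\Phi\in H^3(M;\bR)$, giving rise to $\cH_\chi$, with the following properties.
\begin{enumerate}
\item For all large $k$ the class $\Phi+k[B]$ contains a torsion-free $G_2$-structure.
\item After rescaling, the metrics converge as $k\to\infty$, in the Gromov-Hausdorff sense, to $B$ with the metric induced by $h$.
\item Given a neighbourhood of $L$, for large $k$ the structure can be chosen so that all fibres of $\pi$ outside this neighbourhood are co-associative.
\end{enumerate}
\end{thm}

\begin{thm}
Let $h$ be a nondegenerate positive section of $\cH_\chi$ which avoids excess $-2$ classes. Then there are $\pi:M\to B$ and $\Phi$, giving rise to $\cH_\chi$, such that for all large $k$ the class $\Phi+k[B]$ contains a closed positive form for which every fibre is co-associative.
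\end{thm}

Since $\pi_1(M)=\pi_1(B)$, the metrics in Theorem 1 have holonomy exactly $G_2$ when $\pi_1(B)$ is finite \cite{J}. Our results differ from the literal conjecture in three ways.
\begin{enumerate}
\item We assume nondegeneracy, as is done in the later formulation of Donaldson and Scaduto \cite{DS}.
\item We build $M$ from $h$, rather than prescribing it. Some restriction of this kind is necessary: in Section 7 we show that the conjecture is false for an arbitrary prescribed fibration.
\item In Theorem 1 we do not prove that the fibres close to $L$ can be made co-associative. This part of the conjecture remains open.
\end{enumerate}
We do not construct maximal sections, and we know of no example over $S^3$.

The difficulty is one of scales. If the fibres have diameter $s$, the curvature concentrates along the critical set at the scale $\ell=s^{4/3}$. Joyce's existence theorem \cite{J} then needs an error much smaller than $\ell^{7/2}$ in $L^2$, while the natural approximate solution has error about $\ell^3$. We regain the factor $\ell^{1/2}$ by differentiating along the link. This leaves a borderline problem, and we get the remaining small gain from Widman's hole-filling device \cite{W}, based on a Poincar\'e inequality in the model space. No deformation theory for branched sections is needed.

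The closest earlier work is that of Yang Li. He found the Calabi-Yau metric on $\bC^3$ which is our local model \cite{L1} (see also \cite{CR}, \cite{Sz}), and used it to describe collapsing K3-fibred Calabi-Yau $3$-folds by gluing \cite{L2}. That corresponds to the case $B=S^1\times S^2$ with a circle symmetry, and we owe to it the picture of the different regions. The passage to torsion-free structures in general is described as open in \cite{DS}, and still as a hope in \cite{L3}. KL fibrations originate with Kovalev \cite{K}; for fibrations of twisted connected sums see Englebert \cite{E}. Our treatment of the fibres uses the method of definite triples \cite{D2}, \cite{F}, and the final nonlinear equation is Joyce's.

\section{Adiabatic data}

We write $g_B$ for the metric induced by $h$, $\nu$ for its volume form and $e^1,e^2,e^3$ for a local oriented orthonormal coframe. Until Section 6.3 we assume that $h$ is as in Theorem 1.

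\subsection{The condition along the link}

Near a component of $L$ take co-ordinates $(\tau,w)$, with $w=x+iy$, $r=|w|$ and $L=\{r=0\}$. A function is $O(r^a)$ if this bound holds for it and for all its iterated derivatives along $\partial_\tau,r\partial_x,r\partial_y$.

\begin{defn}
A positive section is {\em nondegenerate} if near each component of $L$ there are oriented co-ordinates in which
$$h=h(\tau)+xh_2(\tau)+yh_3(\tau)+\Re(b(\tau)w^{3/2})\,\delta+O(r^2),$$
where $h_1=h'(\tau),h_2,h_3$ are orthonormal and orthogonal to $\delta$, and $b$ has no zeros.
\end{defn}

For a maximal section which is smooth in orbifold charts, as in \cite{D}, Taylor's theorem gives such an expansion with some term homogeneous of degree $3/2$ in $w$. The maximal equation makes this term harmonic, so the only additional requirement is $b\neq0$.

Put $c_1=4\sqrt2\pi/3$. After multiplying $w$ by a complex function of $\tau$, and rotating $h_2,h_3$, there is a function $n(\tau)>0$ such that
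\begin{equation}\label{hhat}
h=\hat h+O(r^2),\qquad \hat h=h(\tau)+n(xh_2+yh_3)-\tfrac12c_1n^3\,\Re(w^{3/2})\,\delta .
\end{equation}
Then $g_B=d\tau^2+n^2|dw|^2+O(r)$. The new co-ordinate $w$ is defined only up to a cube root of unity, which may appear as monodromy along $L$.

\subsection{The Torelli theorem}

A hyperk\"ahler triple is a triple of closed $2$-forms with $\omega_i\wedge\omega_j=2\delta_{ij}\mu$ for a volume form $\mu$. We fix the handedness by requiring that $\nu+\sum\omega_i\wedge e^i$ be positive. Its dual $4$-form is then $\mu+\sum\omega_i\wedge *e^i$.

We use the Torelli theorem in the following form \cite{BPV}, \cite{KT}. Take three orthonormal vectors in $\Lambda\otimes\bR$. If no $-2$ class is orthogonal to all three, they are the classes of a hyperk\"ahler triple on a marked K3 surface, unique up to a unique isomorphism. If the only such classes are $\pm\delta$, the same holds for an orbifold with one point modelled on $\bC^2/\pm1$ and second cohomology $\delta^\perp$. These structures vary smoothly with the vectors.

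Thus $dh$ defines a bundle of hyperk\"ahler K3 surfaces of volume $1/2$ over $B\setminus L$. The vectors $h_i(\tau)$ define a bundle ${\cal X}\to L$ of orbifolds, with triples $\omega_i^\orb$.

\subsection{Adapted forms}

A connection $H$ on a fibration splits the forms into pieces $\Omega^{p,q}$, of horizontal degree $p$. Then $d=d_f+d_H+F_H$, where $d_f$ is the derivative along the fibres and $F_H$ is a curvature term. Let $\cF^p$ be the ideal generated by pull-backs of $p$-forms, so $\cF^1$ consists of the forms vanishing on the fibres. For a closed form in $\cF^p$ of degree $p+2$, the cohomology classes of the $(p,2)$ component make up a closed $\cH$-valued $p$-form, its {\it periods}.

\begin{defn}
Forms $A,\Theta,N$ of degrees $3,4,4$ are {\em adapted} if at each point there are a horizontal subspace $H$ and vertical forms $\omega_i$, with $\omega_i\wedge\omega_j=2\delta_{ij}\mu$ and the handedness above, such that
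$$A=\sum\omega_i\wedge e^i+A^{3,0},\qquad \Theta=\sum\omega_i\wedge *e^i,\qquad N=\mu+N^{2,2}+N^{3,1}.$$
\end{defn}

For adapted forms, $s^2\Theta+s^4N$ is the dual of $\nu+s^2A$ apart from the effect of $A^{3,0},N^{2,2},N^{3,1}$.

We quote some facts from Section 2 of \cite{D}. Let $\omega=\sum\omega_i\wedge e^i$ be fibrewise hyperk\"ahler with classes $dh$. There is a unique connection with $d_H\omega=0$ and $d_H\mu=0$. For this connection $\sum\omega_i\wedge *e^i$ is closed if and only if $h$ is maximal. There is also $\lambda\in\Omega^{3,0}$, unique up to a pull-back, such that $\omega+\lambda$ is closed.

On a hyperk\"ahler K3 surface, an exact form $\zeta$ has a primitive $I\zeta$ found by solving scalar Poisson equations for functions of mean zero:
$$\begin{array}{lll}
\deg\zeta=1:& I\zeta=f,&\Delta f=d^*\zeta;\\
\deg\zeta=2:& I\zeta=d^*\sum f_j\omega_j,&\sum(\Delta f_j)\omega_j=2\zeta^+;\\
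\deg\zeta=3:& I\zeta=\sum f_j\omega_j,&\sum(\Delta f_j)\omega_j=2(d^*\zeta)^+;\\
\deg\zeta=4:& I\zeta=d^*(f\mu),&(\Delta f)\mu=\zeta.
\end{array}$$
The middle cases hold because $\Delta=2d^+d^*$ on self-dual forms and an exact anti-self-dual form is zero.

\begin{lem}
Let $A\in\cF^1$, $\Theta\in\cF^2$ and $N$ be closed forms over an open subset of $B\setminus L$. Suppose that $A^{1,2}=\omega$ is hyperk\"ahler, that $A,\Theta$ have periods $dh,*dh$, and that $N$ has fibre integral $1/2$. Then the forms can be made adapted by adding exact forms.
\end{lem}

{\bf Step 1.} The differences $\sum\omega_i\wedge*e^i-\Theta^{2,2}$ and $\mu-N^{0,4}$ are exact on the fibres. Apply $I$, extend to the total space, and add the exterior derivatives to $\Theta$ and $N$. This makes the differences zero.

{\bf Step 2.} The map taking vertical vectors $(Y_1,Y_2,Y_3)$ to the three $1$-forms $\iota_{Y_j}\omega_i-\iota_{Y_i}\omega_j$ is an isomorphism \cite[Lemma 2]{D}. So there is a unique $H$ with $A^{2,1}=0$, and then $d_H\omega=0$. Write
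$$d_H\mu=-d_fN^{1,3}=\sum D_i\,e^i\wedge\mu .$$
The $D_i$ have mean zero on the fibres. Adding $d(\sum f_i*e^i)$ to $A$ changes $H$ by the vector fields $Y_i$ corresponding to $\pm(df_1,df_2,df_3)$. Inverting the map in a quaternionic frame, one finds that $Y_i$ is $\pm\frac12\nabla f_i$ plus Hamiltonian fields for the other two forms $\omega_j,\omega_k$. Hence $D_i$ changes by $\pm\frac12\Delta f_i$, and we can arrange that $d_H\mu=0$.

{\bf Step 3.} Now $d_H\mu=0$ and, by maximality, $d_H\Theta^{2,2}=0$. So $N^{1,3}$ and $\Theta^{3,1}$ are closed on the fibres, hence exact. We remove them using $I$, as in Step 1. This proves the lemma.

\section{Near the singular fibres}

We work over $U=\{r<r_0\}$, for one component of $L$ at a time. We fix a small constant $c$, and then take $r_0$ much smaller.

\subsection{The manifold}

On $\bC^3$ let $E$ be the Euler vector field, use the convention $dd^c=i\partial\bar\partial$, and put
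$$w=\sum z_j^2,\quad \Omega=\sqrt2\,dz_1dz_2dz_3,\quad \xi=\tfrac13\iota_E\Omega,\quad u=(|z|^2+|w|)^{1/2}.$$
Thus $d\xi=\Omega$. Setting $\omega_1=dd^cu$ and $\Omega=dw\wedge(\omega_2-i\omega_3)$ defines the Eguchi-Hanson triple on each smooth fibre of $w$, and a flat triple $\omega_i^\flat$ on the cone $Q=\{w=0\}=\bC^2/\pm1$. The map
\begin{equation}\label{triv}
(z^\flat,w)\mapsto z=z^\flat+\frac{w\,\overline{z^\flat}}{2|z^\flat|^2}
\end{equation}
identifies $\{|z^\flat|^2>r/2\}\subset Q\times\bC$ with the complement of the vanishing cycles $\{|z|^2=r\}$. On $Q\times\bC$, with the product complex structure, we have the corresponding objects $u_\flat=|z^\flat|$, $\Omega_\flat=dw\wedge(\omega_2^\flat-i\omega_3^\flat)$ and $\xi_\flat=\frac13\iota_E\Omega_\flat$.

Using normal co-ordinates, identify a neighbourhood of the singular point in each fibre of ${\cal X}$ with $\{|z^\flat|<4c\}$, so that $\omega_i^\orb$ agrees with $n^2\omega_i^\flat$ at the vertex. The difference is even on $\bC^2$, so it vanishes to second order. The choices form a copy of the connected group $SO(3)$, so this can be done smoothly around $L$. When $w$ is multiplied by a cube root of unity we multiply $z$ by the cube root of unity which induces this. All our formulae are invariant under that change.

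Now use (\ref{triv}) to glue $L\times\{|z|<3c,\ r<r_0\}$ to the product of ${\cal X}\setminus\{|z^\flat|\le2c\}$ with the disc. This gives a smooth manifold $M_U\to U$ with the required singular fibres. Its smooth fibres are diffeomorphic to the resolutions of the orbifolds. They are marked by $\delta^\perp$ and the vanishing cycle $\delta$.

We need some notation for estimates. Let $m$ be a positive function of $|z|$, equal to $|z|^{1/2}$ for $|z|\le2c$ and constant for $|z|\geq3c$, and put
$$\eta=r/m^4 .$$
Both $m$ and $\eta$ are bounded. Let $V$ be a lift of $\partial_\tau$ which is the co-ordinate field in the chart $(\tau,z)$ and is pulled back from ${\cal X}$ outside it. Over $U\setminus L$ let $G$ be the metric
$$r^{-2}(d\tau^2+|dw|^2)+|z|^{-2}|dz|^2,$$
with the last term continued by a fixed metric on ${\cal X}$ outside the chart. It has bounded geometry. A tensor $T$ is $O(f)$ if $|\nabla^j{\cal L}_V^iT|_G\le C_{ij}f$ for all $i,j$. We give the forms $\nu,A,\Theta,N$ the weights
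$$r^3,\qquad rm^2,\qquad r^2m^2,\qquad m^4 .$$
A change in one of these forms, or in a primitive of it, has {\it relative size} $f$ if it is $O(f\cdot\mbox{weight})$.

\subsection{Model forms}

We write $\alpha$ for any one of $A,\Theta,N$, and $\beta$ for a primitive. The Eguchi-Hanson forms are $\alpha_\EH=d\beta_\EH$, where the three primitives are
\begin{equation}\label{prim}
\begin{split}
\beta^A&=-n^2d\tau\wedge d^cu+n^3\Re\xi,\\
\beta^\Theta&=n^4dx\wedge dy\wedge d^cu+n^3d\tau\wedge\Im\xi,\\
\beta^N&=\tfrac12n^4d^cu\wedge dd^cu .
\end{split}
\end{equation}
The same formulae on $Q\times\bC$ define $\alpha_\flat=d\beta_\flat$. On the product of ${\cal X}$ with the disc, extend $\omega_i^\orb$ so that its contraction with $V$ vanishes, and put
\begin{align*}
A_\orb&=d\tau\wedge\omega_1^\orb+d\big(n(x\omega_2^\orb+y\omega_3^\orb)\big),\\
\Theta_\orb&=\tfrac12d\big(n^2(x\,dy-y\,dx)\wedge\omega_1^\orb\big)+n\big(dy\wedge d\tau\wedge\omega_2^\orb+d\tau\wedge dx\wedge\omega_3^\orb\big).
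\end{align*}
Let $N_\orb$ be a closed form on ${\cal X}$ extending the volume form of the fibres. This exists because the volume is constant.

In all three cases the forms are closed, with $A\in\cF^1$ and $\Theta\in\cF^2$, and they are adapted up to terms of relative size $r$. Indeed the terms arising from dependence on $\tau$, and from $g_B-d\tau^2-n^2|dw|^2$, have this size. In the Eguchi-Hanson case $H$ is spanned by $\partial_\tau$ and the $dd^cu$-orthogonal complement of the fibres. That complement is a complex line, so $\Omega$ has pure type $(1,2)$.

From (\ref{triv}) and the choice of normal co-ordinates:
\begin{equation}\label{compare}
\begin{split}
&\alpha_\EH-\alpha_\flat\ \mbox{ has relative size }\eta\mbox{ where }\eta\le1/2,\\
&\alpha_\orb-\alpha_\flat\ \mbox{ has relative size }m^2+r .
\end{split}
\end{equation}
In the second line we are on $Q\times\bC$, and use $z^\flat$ in place of $z$.

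We want primitives which respect the filtration. Let $K_\infty$ and $K_0$ be the homotopy operators given by integrating along the rays $\lambda z^\flat$, from infinity and from the vertex. They preserve each $\cF^p$. They also preserve a bound $O(r^am^b)$, and satisfy $dK+Kd=1$ on such forms, when $b<0$ and $b>0$ respectively. Put $\zeta=K_\infty(\xi-\xi_\flat)=O(r^2m^{-2})$, so that
$$\xi-\xi_\flat-d\zeta=K_\infty(\Omega-\Omega_\flat)\in\cF^1 .$$
Add the closed forms $d(n^3\Re\zeta)$ and $n^3d\tau\wedge\Im d\zeta$ to $\beta_\flat^A$ and $\beta_\flat^\Theta$, and then define
$$\beta_\orb=\beta_\flat+K_0(\alpha_\orb-\alpha_\flat).$$
Now (\ref{compare}) holds for the primitives too. Their differences lie in $\cF^1$ in the case of $A$, and in $\cF^2$ in the case of $\Theta$.

Let $\chi_1(|z|)$ be a cut-off function rising from $0$ to $1$ on $c\le|z|\le2c$. Let $\chi_2(\eta)$ be $1$ for $\eta\le c$ and $0$ for $\eta\ge2c$. Set
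$$\beta'=\beta_\EH+\chi_1(\beta_\flat-\beta_\EH)+\chi_2(\beta_\orb-\beta_\flat).$$
Define $\alpha'=d\beta'$ for $|z|\le2c$ and $\alpha'=\alpha_\orb$ elsewhere. Then $A'\in\cF^1$, $\Theta'\in\cF^2$ and
\begin{equation}\label{two}
\begin{split}
&\beta'-\beta_\EH\ \mbox{ has relative size }m^2,\\
&\beta'-\beta_\orb\ \mbox{ has relative size }\eta\mbox{ where }\eta\le c .
\end{split}
\end{equation}

We claim that the forms $\alpha'$ are adapted up to relative size $\eta m^2$. Note that $r\le C\eta m^2$. Where $\chi_2\ne1$ the function $\eta$ is bounded below, and where $\chi_1\neq0$ the function $m$ is. In these regions the claim follows from (\ref{two}). In the remaining region $\alpha'=\alpha_\EH+\alpha_\orb-\alpha_\flat$. Near $\alpha_\flat$ the adapted triples are cut out transversely by a smooth algebraic equation ${\cal Q}=0$, uniformly so after dividing by the weights. Taylor's theorem and (\ref{compare}) give
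$${\cal Q}(\alpha')={\cal Q}(\alpha_\EH)+{\cal Q}(\alpha_\orb)-{\cal Q}(\alpha_\flat)+O(\eta m^2)=O(\eta m^2),$$
as claimed.

\subsection{Correcting the models}

\begin{prop}
Over $U\setminus L$ there are closed adapted forms $\alpha=\alpha'+d\beta''$, with $\beta''$ of relative size $\eta m$, such that $A$ and $\Theta$ have periods $dh$ and $*dh$.
\end{prop}

{\bf Step 1: the periods.} The forms $A'$ and $A_\orb$ have the same periods on $\delta^\perp$. The integral of $\Omega$ over a thimble is $c_1w^{3/2}$. So the periods of $A'$ are $d\hat h$, and in the same way those of $\Theta'$ are $*dh+O(r)$.

Choose $2$-forms $\rep(e)=O(1)$, linear in $e\in\cH$, which are closed on the fibres and represent $e$. For $\delta^\perp$ use forms on ${\cal X}$ supported away from the singular points. For $\delta$ use the pull-back, by $z\mapsto z/w^{1/2}$, of an odd Thom form for the sphere in $\{w=1\}$. Add $d\,\rep(h-\hat h)$ to $A'$.

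Since $h$ is maximal, $*dh$ is closed. Radial integration in $w$ writes the discrepancy in the periods of $\Theta'$ as the derivative of an $\cH$-valued $1$-form with coefficients $O(r^2)$. We apply $\rep$ to this and correct $\Theta'$ in the same way. Both corrections have relative size $\eta m^2$.

{\bf Step 2: a linear estimate.} Let $\omega_i'$ now denote the components of the corrected $A^{1,2}$, and put $\mu'=\frac16\sum(\omega_i')^2$. Give the fibres the metric with volume form $\mu'$ for which the $\omega_i'$ are self-dual. By (\ref{two}), the triple $\omega'_i$ is locally within relative size
$$\min(\eta,m^2)+\eta m\le Cr^{1/4}$$
of an Eguchi-Hanson or orbifold triple. The next lemma applies to any family of metrics with this property.

\begin{lem}
If $F=O(r^am^{-3})$ has mean zero on the fibres, then the fibrewise solution of $\Delta f=F$ with mean zero is $O(r^am^{-1})$.
\end{lem}

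We first show that $\sup m|f|\le C\sup m^3|F|$ on each fibre. Otherwise there is a sequence with $r\to0$, $\sup m|f|=1$ and $\sup m^3|F|\to0$. Rescale by $m$ at points where the first supremum is attained. The limit is a non-zero harmonic function bounded by $C/m$ on one of three spaces: Eguchi-Hanson space, $Q$ minus its vertex, or an orbifold fibre minus its singular point. In the last case it has mean zero. The singularities are removable, so the maximum principle gives a contradiction in each case.

Schauder estimates now control the derivatives along the fibres. For the other derivatives, differentiate the equation along $V$ and along $G$-bounded lifts of $r\partial_x,r\partial_y$. Their commutators with $\Delta$ take $O(m^{-1})$ to $O(m^{-3})$, so the lemma follows by induction.

{\bf Step 3: the hyperk\"ahler triple.} For a symmetric trace-free matrix of functions $f=(f_{ij})$, of mean zero, put
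$$\omega_i=\omega_i'+d_fa_i,\qquad a_i=d^*\sum_jf_{ij}\omega_j' .$$
We have $\int\omega_i\wedge\omega_j=\delta_{ij}$ by Step 1, so the trace-free part of $\omega_i\wedge\omega_j/\mu'$ has mean zero. It is equal to
$$F_0+2\Delta f+{\cal R}_1(f)+{\cal R}_2(f,f),\qquad F_0=O(rm^{-3}).$$
Here ${\cal R}_1$ is linear, ${\cal R}_2$ is bilinear, and both involve at most two derivatives. Their coefficients, measured with $G$, are $O(r^{1/4}m^{-2})$ and $O(m^{-4})$.

Since $rm^{-3}\le Cr^{1/4}$, Lemma 2 and the contraction mapping principle, in weighted H\"older spaces, give $f=O(r/m)$ making this expression vanish. Differentiating the fixed point equation, as in Lemma 2, gives the estimates in the base directions. The triple $\omega_i$ is hyperk\"ahler. We add $d(\sum a_i\wedge e^i)$ to $A$; this has relative size $\eta m$.

{\bf Step 4.} We now follow the proof of Lemma 1. The fibre integral of $N'$ is constant, and letting $r\to0$ shows that it is $1/2$. By Lemma 2, the operator $I$ preserves the bound $O(r^am^{-1})$ on forms of degree $1$ and $2$, and the bound $O(r^am)$ on forms of degree $3$ and $4$. Relative size $\eta m$ means $O(r^2/m)$ for $A$, $O(r^3/m)$ for $\Theta$ and $O(rm)$ for $N$. So the corrections in the first and third steps of Lemma 1 have this relative size. In its second step $D_i=O(m^{-3})$, so $\sum f_i*e^i=O(r^2/m)$, as required. At each stage the forms remain adapted up to relative size $\eta m$. This proves Proposition 1.

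\

The orbifold forms have no components of type $A^{3,0},N^{2,2},N^{3,1}$ in the product splitting. So (\ref{two}) and Proposition 1 show that
\begin{equation}\label{high}
A^{3,0},\ N^{2,2},\ N^{3,1}\ \mbox{ have relative size }\eta .
\end{equation}

\subsection{The compact manifold}

The fibres of $M_U$ over $U\setminus L$ are now marked hyperk\"ahler K3 surfaces with periods $dh$. By uniqueness they are identified with the bundle of Section 2.2. Gluing gives the KL fibration $\pi:M\to B$.

The facts quoted in Section 2.3 extend $\Theta$ over $B\setminus L$, and also $A$, using a partition of unity for $\lambda$. To extend $N$, note that $H^4(M_U;\bR)=\bR$, detected by the fibre integral. Since $p_1(M)$ is non-zero on a fibre, there is a closed $4$-form $N_1$ on $M$ with fibre integral $1/2$. Over $U\setminus L$ the form $N$ is cohomologous to a smooth closed form on $M_U$, obtained by replacing $\beta'$ with $\chi_1\beta_\orb$. So $N-N_1$ is exact there, and we can patch the two forms together. The first and third steps of Lemma 1 then correct the result without changing it near $L$.

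After shrinking $U$, we have closed adapted forms over all of $B\setminus L$ which satisfy Proposition 1 near $L$.

\section{Approximate solutions}

\subsection{The model on $\bC^3$}

In this subsection put $\rho=(1+|z|^2)^{1/4}$ and $R=(r^2+\rho^2)^{1/2}$ on $\bC^3$. We use the following theorem of Li (\cite[Section 6]{L1}; see also \cite[Section 2]{L2}).

\begin{prop}[Li]
There is a smooth function $u_*$ on $\bC^3$ such that the K\"ahler form $dx\wedge dy+dd^cu_*$ and $\Omega$ define a Calabi-Yau structure. The metric has bounded geometry at the scale $\rho$ and is uniformly equivalent to
$$g=|dw|^2+(1+|z|)^{-1}|dz|^2 .$$
For every $\epsilon>0$ and $j\ge0$,
\begin{equation}\label{li}
\big|\nabla^j\big(u_*-(|z|^2+R)^{1/2}\big)\big|\le C_{j,\epsilon}\,R^{-1+\epsilon}\rho^{-j}.
\end{equation}
\end{prop}

By the maximum principle $u_*$ is invariant under multiplication of $z$ by cube roots of unity. Since $R-r=\rho^2/(R+r)$, the bound (\ref{li}) also holds for $u_*-u$ where $r\ge\rho$. It holds for $u_*-|z|$ where $r\le2\rho$ and $R$ is large.

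\subsection{Gluing}

Let $s$ be small. Extend $r$ and $m$ to positive functions outside $M_U$, and cut off $V$ by a function of $r$ near the boundary of $U$. On $M$ put
$$\ell=s^{4/3},\quad R_1=s^{5/4},\quad \rho=(\ell^4+s^4m^4)^{1/4},\quad R=(r^2+\rho^2)^{1/2},\quad \cE=\frac{\ell^3}{R\rho^2}.$$
Near the critical set, $\rho/\ell$ and $R/\ell$ are the functions of Section 4.1 in the co-ordinate $z/\ell^{1/2}$. We write $\approx$ for equivalence with constants independent of $s$. We have $\rho^4\ge C^{-1}\ell^3R$ everywhere. Where $R\ge R_1$ it follows that $\rho\approx sm$ and $\cE\le Cs^{1/8}$.

For a metric depending on $s$, write $T\prec f$ if $|\nabla^j{\cal L}_V^iT|\le C_jf\rho^{-j}$ for $i=0,1$ and all $j$.

\begin{prop}
For small $s$ there are a closed positive form $\phi$ and a closed $4$-form $\Psi$ on $M$ with the following properties.
\begin{enumerate}
\item $[\phi]=\mathrm{Vol}(B)[B]+s^2\Phi$, where $\Phi$ is independent of $s$ and gives rise to $\cH_\chi$.
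\item The metric has bounded geometry at the scale $\rho$, and $\phi\prec1$. On $\{R\le R_1\}$ it is uniformly equivalent to $d\tau^2+\ell^2g$, in the co-ordinate $z/\ell^{1/2}$.
\item The form $\psi=\phi-*\Psi$ satisfies $\psi\prec R$ where $R\le R_1$. For every $\epsilon>0$ it satisfies $\psi\prec s^{-\epsilon}\cE$ where $R\ge R_1$.
\end{enumerate}
\end{prop}

We use a pair of closed forms in each of three regions. Put $\nu_0=n^2d\tau\wedge dx\wedge dy$. Radial integration gives $\nu-\nu_0$ a primitive of relative size $r$.

{\it The adiabatic region: $R\ge R_1$, $r\ge\rho$.} Take $\nu+s^2A$ and $s^2\Theta+s^4N$. The metric of $\nu+s^2\omega$ is equivalent to $G$, with horizontal lengths multiplied by $r$ and vertical lengths by $\rho$. Thus a change of relative size $f$ in $\nu,A,\Theta,N$, lying in $\cF^3,\cF^1,\cF^2,\cF^0$ respectively, contributes $\prec f$. Each additional horizontal degree gains a factor $\rho/r$. A change of relative size $f$ in a primitive, lying at most one step lower in the filtration, contributes $\prec fR$. By (\ref{high}),
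$$\psi\prec\eta\rho^2/r^2\approx\cE .$$
Outside $M_U$ this says $\psi\prec s^2$, which holds by compactness.

{\it The orbifold region: $R\ge R_1$, $r\le2\rho$.} Take $\nu_0+s^2A_\orb$ and $s^2\Theta_\orb+s^4N_\orb$. The errors come from the terms with a factor $x$ or $y$, which are $\prec R$, and from the $(1,3)$ part of $N_\orb$, which is $\prec\rho$. Since $R\le Cs$ here, $\psi\prec R\le C\cE$.

{\it The core: $R\le2R_1$.} Replace $u$ in (\ref{prim}) by $u_s(z)=\ell^{1/2}u_*(z/\ell^{1/2})$, and take $\nu_0+s^2d\beta^A$ and $s^2d\beta^\Theta+s^4d\beta^N$. The form $\kappa=dx\wedge dy+s^2dd^cu_s$, with $s^2\Omega$, is Li's structure with lengths scaled by $\ell$. Up to terms containing $n'(\tau)$, our two forms are
$$n^2d\tau\wedge\kappa+n^3s^2\Re\Omega,\qquad \tfrac12n^4\kappa^2-n^3s^2d\tau\wedge\Im\Omega ,$$
and these are dual to each other. The omitted terms are $\prec R$, since $s^2\xi\prec R$ and $s^2d^cu_s\prec\rho$.

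We join the three pairs by applying a partition of unity to their primitives. Use cut-off functions of $r/\rho$ and $R/R_1$, whose differentials are $\prec1/R$. It suffices to show that on the overlaps the forms differ by $\prec s^{-\epsilon}\cE$ and the primitives by $\prec s^{-\epsilon}\cE R$.

On the overlap of the first two regions $r\approx\rho\approx R$. The primitives differ by $(\beta'-\beta_\orb)+\beta''$, the first term being zero outside the chart, and by the primitive of $\nu-\nu_0$. These have relative size $\eta\approx\cE$, as required.

On the overlaps with the core $R\approx R_1$, so
$$m\le CR_1/s=Cs^{1/4}=C(\ell/R_1)^3\le C\cE .$$
Where $r\ge\rho$ we compare both primitives with $\beta_\EH$. The adiabatic one differs from it by relative size $m$, by (\ref{two}) and Proposition 1. By (\ref{li}),
$$s^2(u_s-u)\prec\ell^3R^{-1}(R/\ell)^\epsilon .$$
So the core primitive differs from it by $\prec s^{-\epsilon}\cE\rho$, and the derivative of this difference is $\prec s^{-\epsilon}\cE$.

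Where $r\le2\rho$ we compare both with $\beta_\flat$, and use (\ref{li}) to replace $u_s$ by $|z|$. The remaining objects are smooth across $w=0$. Rescale $z^\flat$ by $m^2$ and $w$ by $R$. Then the map (\ref{triv}), the complex structure and the form $\Omega/(Rm^2)$ depend smoothly on the parameter $R/m^4\approx\cE$, and reduce to the product case when it is zero. So the estimates (\ref{compare}), for forms and primitives, hold with $R$ in place of $r$, also in the definitions of $G$ and $\eta$. This gives the required bounds.

In particular $\phi$ is everywhere close to a positive form, and items 2 and 3 follow. For item 1, the glued forms coming from $A$, for two values of $s$, differ by an exact form on $M$. This defines $\Phi$. Its image in $H^1(B\setminus L;\cH)$ is represented by $dh$, and the restriction map from $H^1(B;\cH)$ is injective. This proves Proposition 3.

\

The set where $R\approx a$ and $\rho\approx b$ has volume at most $Ca^2b^4$. Summing over dyadic values of $a$ and $b$,
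\begin{equation}\label{mass}
\int_M\cE^2\le C\ell^6|\log s|^2 .
\end{equation}

\section{The projection onto exact forms}

\subsection{A Poincar\'e inequality}

A point of $\bC^3$ can be written as
$$z=e^{i\theta}(pf_1+iqf_2),\qquad p\ge q\ge0,$$
where $f_1,f_2,f_3$ is an oriented orthonormal frame of $\bR^3$. Then $r=p^2-q^2$. For $T\ge1$ let $D_T=\{\max(r,q^{1/2})<T\}$. This is star-shaped, and $R\approx T$ on the annulus $D_{2T}\setminus\overline{D_T}$.

\begin{lem}
Every closed $L^2$ form $\beta$ of degree $2$ or $3$ on this annulus has a primitive with $L^2$ norm at most $CT\|\beta\|_{L^2}$. The norms are defined by $g$, and $C$ is independent of $T$.
\end{lem}

The group $U(1)\times SO(3)$ acts on the annulus by isometries, and a fixed basis of its Lie algebra gives vector fields of length at most $CT$. By Cartan's formula, $\beta$ differs from its average by the derivative of a form of norm at most $CT\|\beta\|$. So we may assume that $\beta$ is invariant. We may also work where $r,q>0$. The complement has codimension $2$, hence zero capacity, so an equation $d\beta'=\beta$ between $L^2$ forms extends across it.

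Put $\sigma_1=\langle df_2,f_3\rangle$, $\sigma_2=\langle df_3,f_1\rangle$ and $\sigma=\langle df_1,f_2\rangle-d\theta$, so that $d\sigma=\pm\sigma_1\wedge\sigma_2$. Expanding $dz$, and using $p\ge1$ and $p-q\le r/p$, we find
$$g\approx dr^2+r^2d\theta^2+p^{-1}dq^2+p(\sigma^2+\sigma_2^2)+p^{-1}q^2\sigma_1^2 .$$
We use the right-hand metric. Its volume density is $rq\,dr\,dq$. The stabiliser of a point reverses the signs of $\sigma_1$ and $\sigma_2$, so there is an orthogonal decomposition
$$\beta=\beta_0+\sigma\wedge\beta_1+d\sigma\wedge\beta_2+\beta_3\,\sigma\wedge d\sigma ,$$
where the $\beta_i$ are $\theta$-invariant forms in $(r,q,\theta)$.

Since $\beta$ is closed, $d\beta_0=0$, $\beta_1=-d\beta_2$ and $\beta_3$ is constant. But $|\sigma\wedge d\sigma|^2=1/(pq^2)$ is not integrable at $q=0$, so $\beta_3=0$. Hence $\beta-\beta_0=d(\sigma\wedge\beta_2)$, and this primitive is acceptable because $|\sigma|/|d\sigma|=qp^{-1/2}\le CT$.

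It remains to treat $\beta_0$. The domain in the $(r,q)$-plane is the union of the rectangles
$$S_1=(T,2T)\times(0,4T^2),\qquad S_2=(0,2T)\times(T^2,4T^2).$$
On $S_1$ we have $q^2\le CT^2p$, so Hardy's inequality gives
\begin{equation}\label{hardy}
\int_0^{4T^2}f^2q\,dq\le\int_0^{4T^2}f_q^2\,q^3\,dq\le CT^2\int_0^{4T^2}f_q^2\,pq\,dq\qquad\mbox{if }f(4T^2)=0 .
\end{equation}
On $S_2$ we have $p\approx T^2$. There are three kinds of term in $\beta_0$.

The terms $F\,dr\wedge dq$ and $F\,dr\wedge dq\wedge d\theta$ have squared norms $\int F^2pqr$ and $\int F^2pq/r$. We solve $d(a\,dr+b\,dq)=F\,dr\wedge dq$, and have to bound the integral of $a^2+pb^2$ with weight $qr$ or $q/r$ respectively. For the part of $F$ supported in $S_1$, take $a=\int_q^{4T^2}F\,dq'$ and use (\ref{hardy}). The remaining part is supported in $S_2$. For it take $b=-\int_r^{2T}F\,dr'$ when the weight is $qr$, and $b=\int_0^rF\,dr'$ when it is $q/r$. The bounds follow from Hardy's inequality and from the Cauchy-Schwarz inequality respectively.

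The last kind of term is $df\wedge d\theta$ for a function $f(r,q)$, with squared norm $\int(f_r^2+pf_q^2)q/r$. Finiteness of this integral forces the boundary value of $f$ on $\{r=0\}$ to be constant, and we take it to be zero. The primitive $f\,d\theta$ has squared norm $\int f^2q/r$. On $S_2$ this is bounded as required by the Cauchy-Schwarz inequality in $r$. On $S_1$ it is then bounded by (\ref{hardy}), applied to $f$ cut off in $S_1\cap S_2$. This proves Lemma 3.

\

The same estimate holds for smooth closed $3$-forms on the product of the annulus with a circle of any length, possibly twisted by a cube root of unity. To see this, let $K$ be orthogonal projection to the closed forms on the annulus, followed by the primitive of least norm. Then $\|K\|\le CT$ in degrees $2$ and $3$, and $dK+Kd=1$ on $2$-forms. If $a_0+d\tau\wedge a_1$ is closed then $Ka_0-d\tau\wedge Ka_1$ is a primitive for it.

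\subsection{The main estimate}

Let $P$ be the $L^2$-orthogonal projection onto exact $3$-forms on $(M,\phi)$. For $0<\gamma\le1/2$ put
$$W=\big(\ell/\min(R,R_1)\big)^\gamma,\qquad
\|a\|_*=\|a\|_{C^{1/2}}+\ell^{-3}\big(\|Wa\|_{L^2}+\|W{\cal L}_Va\|_{L^2}\big).$$
The H\"older norm is the scale-invariant one, taken on balls of radius a small multiple of $\rho$.

\begin{prop}
There are $\gamma>0$ and $C$, independent of $s$, such that $\|Pb\|_*\le C\|b\|_*$ for all smooth $3$-forms $b$.
\end{prop}

Write $a=Pb$.

{\bf Step 1.} Let $T_j\subset M$ be the tube around the critical set with cross-section $D_{2^j}$, in the co-ordinate $z/\ell^{1/2}$. Let $J$ be the largest index with $T_J\subset\{R\le R_1\}$, so $2^J\approx R_1/\ell$. Put
$$I_j=\int_{T_j}|a|^2,\qquad I_j'=\int_{T_j}|b|^2 .$$
For $0\le j<J$, Section 5.1 gives $a=d\beta$ on $T_{j+1}\setminus T_j$, with $\|\beta\|^2\le C(2^j\ell)^2(I_{j+1}-I_j)$. Take a cut-off function $\chi_j$ which is $0$ near $T_j$ and $1$ near $\partial T_{j+1}$, with $|d\chi_j|\le C/(2^j\ell)$. Then $a'=d(\chi_j\beta)$ satisfies
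$$\|a'\|^2\le C(I_{j+1}-I_j).$$
The form $a-a'$ is closed and compactly supported in $T_{j+1}$. Each component of this tube is an $\bR^6$-bundle over a circle, so $H^3_c(T_{j+1})=0$. Hence $a-a'$, extended by zero, is exact on $M$ and so orthogonal to $a-b$. That is,
$$I_{j+1}=\int_{T_{j+1}}\langle a,a'\rangle+\langle b,a-a'\rangle .$$
It follows that $I_{j+1}\le C(I_{j+1}-I_j)+CI'_{j+1}$, and therefore
$$I_j\le\vartheta I_{j+1}+I'_{j+1},\qquad\vartheta=1-1/C<1 .$$
Fix $\gamma$ with $4^\gamma\vartheta<1$. Multiply by $4^{-\gamma j}$, sum over $j$, and use $\|a\|_{L^2(M)}\le\|b\|_{L^2(M)}$ for $I_J$ and for the complement of $T_J$. We obtain
\begin{equation}\label{wt}
\|WPb\|_{L^2}\le C\|Wb\|_{L^2}.
\end{equation}

{\bf Step 2.} The form $*(a-b)$ is closed, hence so is its Lie derivative. Also ${\cal L}_Va$ is exact. Thus
$${\cal L}_Va=P\big({\cal L}_Vb+{\cal B}(b-a)\big),\qquad{\cal B}=*^{-1}({\cal L}_V*).$$
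The endomorphism ${\cal B}$ is uniformly bounded, by Proposition 3. So (\ref{wt}) gives $\|W{\cal L}_Va\|_{L^2}\le C\ell^3\|b\|_*$.

{\bf Step 3.} Near the singular fibres, the flow of $V$ translates $\tau$, preserves $r$ and $W$, and changes the metric at a bounded rate. Apply the Sobolev inequality on the circle to the integral of $W^2|a|^2$ over a slice of constant $\tau$. By Steps 1 and 2, each such integral is at most $C\ell^6\|b\|_*^2$.

A ball $D$ of radius comparable to $\rho$ meets only slices in an interval of length $C\rho$. The Schauder estimate for the system $da=0$, $d^*a=d^*b$ therefore bounds the H\"older norm of $a$ on a smaller ball by
$$C\big(\rho^{-7/2}\|a\|_{L^2(D)}+\|b\|_{C^{1/2}}\big)\le C\big((\ell/\rho)^3W^{-1}+1\big)\|b\|_* .$$
Now $(\ell/\rho)^3\le C(\ell/R)^{3/4}\le CW$, so this is the bound we need. Over the rest of $B$ we have $\rho\approx s$ and (\ref{wt}) suffices, since $s^{-7/2}\ell^3W^{-1}\le s^{1/2-\gamma/12}$. This proves Proposition 4.

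\section{Proofs of the theorems}

\subsection{Removing the torsion}

Take $\epsilon=\gamma/48$ in Proposition 3. The H\"older norm of $\psi$ is at most $Cs^{1/8-\epsilon}$. The region $R\le R_1$ has volume at most $CR_1^6$, so it contributes $C\ell^{-3}R_1^4=Cs$ to the other terms of $\|\psi\|_*$. Outside it $W=s^{\gamma/12}$, and we use (\ref{mass}). Altogether
$$\|\psi\|_*\le Cs^{\gamma/24}.$$

We now follow Joyce \cite[Section 10.3]{J}. For a small $3$-form $a$ define a function $f=f(a)$ and a $1$-form $\varpi$ by $f\phi=\frac73\pi_1a$ and $\varpi\wedge\phi=2*\pi_7a$. Then $\tilde\phi=\phi+a$ satisfies
$$*_{\tilde\phi}\tilde\phi=(1+f)*\phi+\varpi\wedge\phi-*a+q(a),$$
where $q$ is a smooth pointwise function of $(\phi,a)$ vanishing to second order at $a=0$. We solve
\begin{equation}\label{fix}
a=P\big((1+f(a))\psi+*q(a)\big).
\end{equation}
The norm $\|\ \|_*$ controls the supremum, and ${\cal L}_V\phi$ is bounded. So the Leibniz rule gives, for small $a,a'$,
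$$\|q(a)-q(a')\|_*\le C(\|a\|_*+\|a'\|_*)\|a-a'\|_*,\qquad\|f(a)\psi\|_*\le C\|a\|_*\|\psi\|_* .$$
By Proposition 4, the iteration starting from $a=0$ converges to a solution of (\ref{fix}) with $\|a\|_{C^{1/2}}\le Cs^{\gamma/24}$.

Write $a=d\beta$ with $\beta$ co-exact. Then (\ref{fix}) gives a quasilinear elliptic system for $\beta$, in divergence form, whose linearisation is close to the Laplacian. So $a$ is smooth, and $|\nabla^ja|\le C_js^{\gamma/24}\rho^{-j}$.

For completeness we give Joyce's argument that $\tilde\phi$ is torsion-free. By (\ref{fix}) and $*\phi=\Psi+*\psi$,
$$d*_{\tilde\phi}\tilde\phi=df\wedge\Psi+d\varpi\wedge\phi .$$
Since $\tilde\phi$ is closed, the left side has no $7$-dimensional component with respect to $\tilde\phi$ \cite[Lemma 1]{D}. Therefore
$$\|df\wedge*\phi+\pi_7(d\varpi\wedge\phi)\|_{L^2}=o(1)\big(\|df\|_{L^2}+\|d\varpi\|_{L^2}\big)$$
as $s\to0$. The identity $\int d\varpi\wedge d\varpi\wedge\phi=0$ gives $\|d\varpi\|^2=3\|\pi_7d\varpi\|^2$. The identity $\int d\varpi\wedge df\wedge\Psi=0$ shows that the two terms on the left have inner product $o(1)\|df\|\|d\varpi\|$. Hence $df$ and $d\varpi$ vanish, and $\tilde\phi$ is torsion-free.

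The form $s^{-2}\tilde\phi$ lies in $\Phi+k[B]$ with $k=s^{-2}\mathrm{Vol}(B)$. This proves item 1 of Theorem 1. For the metric of $\tilde\phi$ the fibres have diameter $O(s)$. The map $\pi$ is a Riemannian submersion, up to a factor $1+o(1)$, outside the thin tube $R\le2R_1$, and inside that tube $|d\tau|=1+o(1)$. This gives item 2.

\subsection{The co-associative fibres}

Fix a compact subset of $B\setminus L$. Near each fibre $X$ over it, $s^{-3}\tilde\phi$ converges smoothly to the product structure on $X\times\bR^3$, uniformly in the base point. The restriction of $\tilde\phi$ to the graph of a small normal field is exact, since $H^3(X)=0$.

For the product structure, normal fields correspond to self-dual $2$-forms and the linearisation of this restriction is $d$ \cite{M}. This is an isomorphism from the self-dual forms orthogonal to the $\omega_i$ onto the exact $3$-forms, with inverse $I$. The implicit function theorem gives a small normal field along each fibre whose graph is co-associative. It depends smoothly on the base point, with small derivative at the scale $s$.

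Cut off these fields near the boundary of a slightly larger compact set, and exponentiate. The resulting map of $M$ is $C^1$-close to the identity, so it is a diffeomorphism isotopic to the identity. Pulling back $\tilde\phi$ proves item 3, and completes the proof of Theorem 1.

\subsection{Closed structures}

Now let $h$ be as in Theorem 2. Using a cut-off function of $r$, change $h$ so that it equals $\hat h$ in a small neighbourhood of $L$. This changes $dh$ by $O(r)$, so the section is still positive. Only $\pm\delta$ can be orthogonal to $3$-planes close to those along $L$, and $|d(\delta\cdot h)|\approx r^{1/2}$. So it still avoids excess $-2$ classes.

Maximality was used only to correct and extend $\Theta$. Omitting those steps, Sections 3 and 4 still give the closed positive form $\phi$. In each of the three regions the $3$-form vanishes on the fibres. All the differences of its primitives lie in $\cF^1$, with the exception of $\rep(h-\hat h)$. For small $s$ that term is now zero on the overlaps. Hence $\phi$ vanishes on every fibre, which proves Theorem 2.

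\section{The choice of fibration}

Finally we show that $M$ cannot be prescribed arbitrarily in Theorem 1, even when $L$ is empty. The point is the topology of the diffeomorphism group of the K3 manifold $X$, an issue which is noted but set aside in \cite{D}.

\begin{prop}
There are a smooth K3 bundle $M\to T^3$ and a class in $H^3(M;\bR)$ such that $\cH_\chi$ has a maximal positive section avoiding $-2$ classes, but no torsion-free $G_2$-structure on $M$ makes the fibres co-associative.
\end{prop}

Baraglia \cite{B} proved that the identity component of ${\rm Diff}(X)$ is not simply connected. So there is a non-trivial $X$-bundle over $S^2$. Its pull-back to $T^2$ by a map of degree one is still non-trivial, because the top cell is attached along a commutator and $\pi_1({\rm Diff}(X))$ is abelian. Let $M$ be the product of this bundle with a circle.

The bundle $\cH$ is trivial, and $H^3(M)\to H^1(T^3;H^2(X))$ is onto. Choose $\chi$ to be given by three classes spanning a positive $3$-plane which is orthogonal to no $-2$ class. The corresponding linear section is maximal.

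Suppose that $M$ had a torsion-free structure with co-associative fibres. It would be Ricci-flat with $b_1=3$, and so would carry three parallel $1$-forms. The fibres are minimal, so these forms restrict to harmonic forms on them, which must vanish. The dual vector fields then define a flat connection which preserves a hyperk\"ahler triple on the fibres. Its holonomy acts trivially on cohomology, so it is trivial by the Torelli theorem. Thus the bundle is trivial, a contradiction.

\end{document}
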